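\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hmargin=1in,vmargin=1in]{geometry}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\SO}{\mathrm{SO}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[A parabolic gap theorem for the Ricci flow]{A parabolic gap theorem for the Ricci flow on ALE 4-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
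Consider an ALE 4-manifold with group $\Gamma$ at infinity. We prove that if its Ricci and self-dual Weyl curvatures have squared $L^2$ norm below a universal multiple of $1/|\Gamma|$, then the Ricci flow exists for all time and converges smoothly to a locally hyperK\"ahler metric. The initial metric is not assumed close to a Ricci-flat one, and there is no hypothesis on its anti-self-dual Weyl curvature, Sobolev constant, or topology. The order $1/|\Gamma|$ is optimal.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and statement of main result}

The \emph{Ricci flow} deforms a Riemannian metric on a manifold $M$ by the equation
\begin{equation}\label{rf}
\frac{\p g}{\p t}=-2\Ric_{g(t)}.
\end{equation}
Suppose that $M$ is an oriented 4-manifold, and let $F=F^++F^-$ be the curvature of the Levi-Civita connection on the bundle $\Lambda^+$ of self-dual 2-forms. Its self-dual part consists of the Weyl tensor $W^+$ and the scalar curvature $R$, and its anti-self-dual part is the trace-free Ricci tensor $E$. We normalize so that
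\[
|F^+|^2=|W^+|^2+\tfrac1{48}R^2,\qquad |F^-|^2=\tfrac14|E|^2 .
\]
Thus $|F|$ is comparable to $|\Ric|+|W^+|$, and $F\equiv0$ exactly when $g$ is locally hyperK\"ahler. An asymptotically locally Euclidean (ALE) metric with $F\equiv0$ is called an \emph{ALE gravitational instanton}. These are Kronheimer's metrics \cite{Kr} and certain finite quotients of them \cite{Su,Wr}.

Dayaprema and Waldron \cite{DW} recently proved a \emph{parabolic gap theorem} for the Yang-Mills flow over such a space. If the self-dual energy of a finite-energy connection is less than $8\pi^2/|\Gamma|$, where $\Gamma$ is the group at infinity, then under a mild decay assumption the flow carries it to an instanton. The connection need not start near an instanton. They contrast this with the analogous problem for (\ref{rf}), where the known theorems require the initial metric to be close to a given Ricci-flat one. In this paper we prove the parabolic gap theorem for (\ref{rf}).

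Three lines of earlier work bear on the question.

\begin{enumerate}[label=\arabic*., wide, labelindent=15pt]
\item \emph{Dynamical stability.} Deruelle and Kr\"oncke \cite{DeK}, Kr\"oncke and Petersen \cite{KP}, and Stolarski and Waldron \cite{SW} prove convergence for metrics near a fixed Ricci-flat ALE metric satisfying suitable stability and integrability conditions, in $L^p\cap L^\infty$ or in weighted H\"older norms; see also \cite{DO1}. The neighborhood depends on the fixed metric. Our hypothesis involves no reference metric, so it is uniform over Kronheimer's moduli space, up to its orbifold boundary.

\item \emph{Integral pinching.} E.~Chen \cite{Ch}, and later Chau and Martens \cite{CM}, prove long-time existence when the full curvature is small in $L^{n/2}$ relative to the Sobolev constant. The underlying manifold is then $\R^n$. We constrain only half of the curvature, and the limit can be any ALE gravitational instanton.

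\item \emph{Bubbling.} Since $W^-$ is unconstrained, the initial metric may contain trees of nearly Ricci-flat bubbles at arbitrarily small scales. Deruelle and Ozuch \cite{DO2} constructed flows in which such bubbles shrink, at a rate governed by the self-dual curvature. We must exclude this in both finite and infinite time. For closed 4-manifolds, a recent preprint \cite{OA} excludes finite-time singularities under a scalar curvature bound. We have no such bound in advance, and do not use that result.
\end{enumerate}

Our main result is the following. See Definition \ref{defn:ale} for the precise meaning of ALE.

\begin{thm}\label{thm:main}
There is a universal constant $\eps_0>0$ with the following property. Let $(M,g_0)$ be an oriented ALE 4-manifold of order $\tau>0$, with group $\Gamma$ at infinity, such that
\begin{equation}\label{gap}
\|F_{g_0}\|_{L^2(M)}^2\le\frac{\eps_0}{|\Gamma|}.
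\end{equation}
Then the complete, bounded-curvature solution of (\ref{rf}) with $g(0)=g_0$ exists for all $t\in[0,\infty)$, and satisfies the following.

\vspace{2mm}
\noindent (a) The norm $\|F(t)\|_{L^2}$ is nonincreasing, and for all $t>0$,
\[
\|F(t)\|_{L^\infty}\le\frac{C}{t}\,\|F(t/2)\|_{L^2},
\]
where $C$ depends only on $|\Gamma|$.

\vspace{2mm}
\noindent (b) Let $\max\{1,\frac4{2+\tau}\}<p<2$. For all $t\ge1$,
\[
\|F(t)\|_{L^\infty}\le Ct^{-\frac2p},\qquad \|F(t)\|_{L^2}\le Ct^{1-\frac2p},
\]
where $C$ depends only on $|\Gamma|$, $p$, and $\|F^+_{g_0}\|_{L^p}$.

\vspace{2mm}
\noindent (c) As $t\to\infty$, $g(t)$ converges, uniformly on $M$ with all derivatives, to an ALE gravitational instanton $g_\infty$ with the same cone at infinity as $g_0$. We have $|g(t)-g_\infty|_{g_\infty}\le Ct^{1-\frac2p}$ for $t\geq1$, with $C$ as in (b), and $g(t)-g_\infty\to0$ in $L^q$ for $q>\frac{2p}{2-p}$.
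\end{thm}

No rescaling or diffeomorphisms are needed in (c). The theorem also yields a differentiable rigidity statement, and on the known spaces it suffices to control either half of $F$.

\begin{cor}\label{cor:main}
(a) An ALE 4-manifold satisfying (\ref{gap}) is diffeomorphic to a Kronheimer space, or to a free finite quotient of one.

\noindent (b) Suppose that $M$ carries an ALE gravitational instanton, and let $g_0$ be any ALE metric on $M$ with the same oriented cone at infinity. If
\[
\int_M|E|^2\le\frac{2\eps_0}{|\Gamma|}\qquad\text{or}\qquad\int_M\Big(|W^+|^2+\frac{R^2}{48}\Big)\le\frac{\eps_0}{2|\Gamma|},
\]
then all conclusions of Theorem \ref{thm:main} hold for $g_0$.
\end{cor}

We do not determine the best value of $\eps_0$. The next result shows that it is at most $2\pi^2$, and that the dependence on $|\Gamma|$ in (\ref{gap}) cannot be improved.

\begin{thm}\label{thm:sharp}
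For each integer $m\ge1$ there is an oriented 4-manifold $M$, with a cyclic group $\Gamma$ of order $m^2+m+1$ at infinity, such that the infimum of $\|F\|_{L^2}^2$ over ALE metrics on $M$ with the given oriented cone equals $2\pi^2/|\Gamma|$. In particular, $M$ carries no gravitational instanton with this cone.
\end{thm}

The proof of Theorem \ref{thm:main} follows the outline of \cite{DW}, which rests on Waldron's use of the self-dual curvature in \cite{Wa}. For the Yang-Mills flow on a gravitational instanton, $F^+$ obeys a closed scalar inequality and its energy decreases automatically. Under (\ref{rf}), $F^+$ is driven by $|F^-|^2$, while $F^-$ is driven by the uncontrolled tensor $W^-$. Two new estimates overcome this. Theorem \ref{thm:hminus} bounds $|F|^2$ in $\dot H^{-1}$ by $\|\nabla F^+\|_{L^2}$, which restores monotonicity. Theorem \ref{thm:epsreg} bounds $F$ pointwise by its local energy, with a constant that is unaffected by bubbling. Both come from the Chern-Weil relation between $|F^+|^2$ and $|F^-|^2$.

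\vspace{5mm}

\section{Topological charge and Sobolev constant}

In this section and the next, $C$ denotes a universal constant, which may change from line to line. We write $\|\cdot\|_p$ for the norm of $L^p(M)$.

\begin{defn}\label{defn:ale}
A complete, connected, oriented 4-manifold $(M,g)$ is \emph{ALE of order $\tau>0$} if the complement of a compact set is identified with $(\R^4\setminus\text{ball})/\Gamma$, for a finite group $\Gamma\subset\SO(4)$ acting freely on $S^3$, in such a way that
\[
|\p^k(g-g_{\rm Euc})|=O(r^{-\tau-k})\qquad\text{for all }k\ge0.
\]
Its \emph{topological charge} is
\[
\kappa(g)=\frac1{2\pi^2}\int_M\big(|F^+|^2-|F^-|^2\big)\,dV.
\]
\end{defn}

The norms of $W^\pm$ are taken as endomorphisms of $\Lambda^\pm$, and $|E|^2=E_{ij}E^{ij}$. The Pontryagin forms of $\Lambda^\pm$ are then
\begin{equation}\label{pont}
\begin{split}
2\pi^2p_1(\Lambda^+)&=\big(|F^+|^2-|F^-|^2\big)\,dV,\\
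2\pi^2p_1(\Lambda^-)&=-\big(|W^-|^2+\tfrac1{48}R^2-\tfrac14|E|^2\big)\,dV.
\end{split}
\end{equation}
By the Gauss-Bonnet and signature formulas \cite{Na}, the difference $\kappa(g)-2\chi(M)-3\operatorname{sign}(M)$ depends only on the oriented space form $S^3/\Gamma$. So $\kappa$ is determined by $M$ and its oriented cone at infinity.

The next lemma is a form of the isoperimetric inequality for the Chern-Simons functional; compare \cite[\S4.4]{DK}.

\begin{lemma}\label{lemma:cs}
Let $\nabla$ be an $\SO(3)$ connection over an oriented 4-manifold $(M,g)$. Let $\Gamma'\subset\SO(4)$ act freely on $S^3$, and let
\[
\Phi:\{\tfrac35r\le|z|\le\tfrac9{10}r\}/\Gamma'\to\Omega\subset M
\]
be a diffeomorphism with $\frac12g_{\rm Euc}\le\Phi^*g\le2g_{\rm Euc}$. Suppose that each hypersurface $\Phi(\{|z|=s\})$ bounds a compact domain $D_s$. Then for some $s$,
\[
\dist\Big(\int_{D_s}p_1(\nabla),\ \frac1{|\Gamma'|}\Z\Big)\le C\int_\Omega|F_\nabla|^2.
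\]
\end{lemma}

\begin{proof}
The Chern-Simons invariant $\mathrm{CS}\in\R/\Z$ of an $\SO(3)$ connection on $S^3$ satisfies
\begin{equation}\label{csS3}
\dist(\mathrm{CS},\Z)\le C\int_{S^3}|F_\nabla|^2.
\end{equation}
This is trivial unless the right side is small. In that case, since $S^3$ is simply connected, Uhlenbeck's theorem \cite{Uh} gives a global Coulomb gauge whose connection form satisfies $\|\alpha\|_{W^{1,2}}\le C\|F_\nabla\|_{L^2}$. The Chern-Simons form is quadratic plus cubic in $\alpha$, so (\ref{csS3}) follows.

Choose $s$ with $s\int_{\p D_s}|F_\nabla|^2\le C\int_\Omega|F_\nabla|^2$. By naturality of the differential character lifting $p_1$ \cite{CS}, the number $|\Gamma'|\int_{D_s}p_1(\nabla)$ is congruent mod $\Z$ to the Chern-Simons invariant of the pullback of $\nabla$ to the cover $S^3\to\p D_s$. Apply (\ref{csS3}) and divide by $|\Gamma'|$.
\end{proof}

Applying the lemma to large annuli on the end of an ALE manifold, we obtain
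\begin{equation}\label{quantized}
\kappa(g)\in\frac1{|\Gamma|}\Z.
\end{equation}

Next we show that small energy controls the Sobolev constant. For hyperK\"ahler metrics the sharp inequality is due to Viaclovsky \cite{Vi}. The idea of bounding the Yamabe constant by the total $\sigma_2$-curvature comes from the closed case \cite{Gu,TV}.

\begin{thm}\label{thm:sobolev}
Let $(M,g)$ be ALE with $\|F\|_2^2\le1/|\Gamma|$, and put $S=|\Gamma|^{1/2}$. Then
\begin{equation}\label{sobolev}
\|f\|_4^2\le S\,\|\nabla f\|_2^2\qquad\text{for all }f\in C_c^\infty(M).
\end{equation}
\end{thm}

\begin{proof}
Interpolating between $g$ and $g_{\rm Euc}$ on $\{\rho<r<2\rho\}$ changes $\|F\|_2^2$ by $O(\rho^{-2\tau})$. For large $\rho$ it does not affect (\ref{sobolev}) for a given $f$. We may therefore assume that $g$ is flat near infinity and that $\|F\|_2^2\le2/|\Gamma|$. Then $\|R\|_2^2$ and $12\|E\|_2^2$ are at most $96/|\Gamma|$.

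Adding one point, $M$ conformally compactifies to a smooth orbifold $\hat M$. Since a point has zero capacity, the Yamabe constant of $\hat M$ is
\begin{equation}\label{yamabe}
Y=\inf_{f\in C_c^\infty(M)}\frac{\int_M(6|\nabla f|^2+Rf^2)}{\|f\|_4^2}\ \ge\ -\|R\|_2\ >\ -\frac{10}S.
\end{equation}
The integral of $R^2-12|E|^2$ over $\hat M$ is conformally invariant, and its value on $S^4$ is $384\pi^2$. Using a conformal factor that equals one except on the flat end, where it is radial, we find that its value on $\hat M$ is
\[
\frac{384\pi^2}{|\Gamma|}+\int_M\big(R^2-12|E|^2\big)\ \ge\ \frac{384\pi^2-96}{|\Gamma|}\ >\ \Big(\frac{60}S\Big)^2.
\]
By a theorem of Akutagawa and Botvinnik \cite{AB,Ak} (see \cite[Theorem 4.1]{Vi}), either $Y=(384\pi^2/|\Gamma|)^{1/2}$, or there is a unit-volume conformal metric on $\hat M$ with constant scalar curvature $Y$. In the second case $Y^2$ is at least the invariant just computed. So $|Y|>60/S$ in both cases, and (\ref{yamabe}) forces $Y>60/S$. Therefore
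\[
6\|\nabla f\|_2^2\ge(Y-\|R\|_2)\|f\|_4^2\ge\frac{50}S\|f\|_4^2.\qedhere
\]
\end{proof}

By Kato's inequality, (\ref{sobolev}) also holds for sections of a bundle with metric connection. It implies the volume bound $\Vol B(y,r)\ge c(S)r^4$ for all $y$ and $r$; see \cite{He}.

\vspace{5mm}

\section{Basic energy estimates}

We measure the energy of an ALE metric by
\[
\theta=S\,\|F\|_2,\qquad S=|\Gamma|^{1/2}.
\]
If $\theta\le1$, then (\ref{sobolev}) holds. Also $|\kappa|<1/|\Gamma|$, so $\kappa=0$ by (\ref{quantized}), and
\begin{equation}\label{halves}
\|F\|_2^2=2\|F^+\|_2^2.
\end{equation}
The basic consequence of (\ref{sobolev}) is that
\begin{equation}\label{absorb}
\int_M|F||\xi|^2\le\|F\|_2\|\xi\|_4^2\le\theta\|\nabla\xi\|_2^2
\end{equation}
for compactly supported sections $\xi$.

\subsection{A flat reference connection}

Let $D$ be the exterior covariant derivative on $\mathfrak{so}(\Lambda^+)$-valued forms. Let $\dot H^1$ be the completion of the compactly supported $\mathfrak{so}(\Lambda^+)$-valued 1-forms in the norm $\|\nabla a\|_2$. We use Taubes's method \cite{Ta} of deforming a connection to an instanton.

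\begin{lemma}\label{lemma:gauge}
If $\theta$ is less than a universal constant, there is a smooth $a\in\dot H^1$ with
\[
F=Da-a\wedge a,\qquad D^*a=0,\qquad\|\nabla a\|_2\le C\|F\|_2.
\]
\end{lemma}

\begin{proof}
Consider $L=D^*\oplus D^+:\dot H^1\to L^2$. The Weitzenb\"ock formula on 1-forms involves only $\Ric$ and $F$, so
\[
\|\nabla a\|_2^2\le2\|La\|_2^2+C\int|F||a|^2.
\]
By (\ref{absorb}), $\|\nabla a\|_2\le2\|La\|_2$ for small $\theta$.

Suppose that $\xi\in L^2$ is orthogonal to the range of $L$. It is smooth by ellipticity. The Weitzenb\"ock formulas on 0-forms and self-dual 2-forms involve only $W^+$, $R$ and $F^+$, so $|\nabla^*\nabla\xi|\le C|F||\xi|$. For a cutoff function $\zeta$, we obtain
\[
\|\nabla(\zeta\xi)\|_2^2\le C\theta\|\nabla(\zeta\xi)\|_2^2+\int|\nabla\zeta|^2|\xi|^2.
\]
Let $\zeta\to1$ with $\|\nabla\zeta\|_\infty\to0$. Then (\ref{sobolev}) gives $\xi=0$. Thus $L$ is an isomorphism.

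We have $\|a\wedge b\|_2\le CS\|\nabla a\|_2\|\nabla b\|_2$. So for small $\theta$, the map
\[
a\mapsto L^{-1}\big(0,\ F^++(a\wedge a)^+\big)
\]
is a contraction of the ball of radius $4\|F\|_2$ in $\dot H^1$. Let $a$ be its fixed point. The connection $\nabla-a$ has anti-self-dual curvature $F-Da+a\wedge a$, and $a$ is smooth by the regularity theory for this equation in Coulomb gauge \cite[\S4.4]{DK}.

The function $b\mapsto\int_Mp_1(\nabla-b)$ is continuous on $\dot H^1$, and it equals $\kappa=0$ for compactly supported $b$. Hence it vanishes at $a$. An anti-self-dual connection with this property is flat.
\end{proof}

\subsection{The curvature density in $\dot H^{-1}$}

\begin{thm}\label{thm:hminus}
There is a universal $\theta_0\in(0,1]$ such that if $\theta\le\theta_0$, then
\begin{equation}\label{hminus}
\int_M\varphi\,|F|^2\le C\theta\,\|\nabla\varphi\|_2\,\|\nabla F^+\|_2
\end{equation}
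for every compactly supported Lipschitz function $\varphi\ge0$, and also for $\varphi=|F^+|$.
\end{thm}

\begin{proof}
Take $a$ from Lemma \ref{lemma:gauge}, so that $\|a\|_4\le CS^{1/2}\|F\|_2$. The Bianchi identity gives $D^*F=2D^*F^+$. Applying $D^*$ to $Da=F+a\wedge a$ and using the Weitzenb\"ock formula, we find
\begin{equation}\label{aeq}
|\nabla^*\nabla a|\le C\big(|\nabla F^+|+|a||\nabla a|+|F||a|\big).
\end{equation}
For a cutoff function $\zeta$, put
\[
Z^2=\int\zeta^2|a|^2|\nabla a|^2+\int|\nabla\zeta|^2|a|^4.
\]
By the Sobolev and H\"older inequalities,
\[
\big\|\zeta|a|^2\big\|_4^2\le8SZ^2,\qquad\big\|\zeta|a|^3\big\|_2\le\|a\|_4\big\|\zeta|a|^2\big\|_4\le C\theta Z.
\]
Pair $\nabla^*\nabla a$ with $\zeta^2|a|^2a$, integrate by parts, and use (\ref{aeq}). This gives
\begin{align*}
\frac12Z^2-3\int|\nabla\zeta|^2|a|^4&\le C\big(\|\nabla F^+\|_2+Z\big)\big\|\zeta|a|^3\big\|_2+C\|F\|_2\big\|\zeta|a|^2\big\|_4^2\\
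&\le C\theta\|\nabla F^+\|_2Z+C\theta Z^2.
\end{align*}
We absorb the last term and let $\zeta\to1$ with $\|\nabla\zeta\|_\infty\to0$. Since $a\in L^4$, we conclude that
\begin{equation}\label{abound}
\big\||a||\nabla a|\big\|_2+\big\||a|^3\big\|_2\le C\theta\|\nabla F^+\|_2.
\end{equation}

Because $\nabla-a$ is flat, the transgression formula gives
\[
\big(|F^-|^2-|F^+|^2\big)\,dV=d\beta,\qquad|\beta|\le C\big(|a||\nabla a|+|a|^3\big).
\]
By Stokes' theorem and H\"older's inequality,
\[
\int\varphi|F|^2=2\int\varphi|F^+|^2-\int d\varphi\wedge\beta\le2\|\varphi\|_4\|F^+\|_2\|F^+\|_4+C\|\nabla\varphi\|_2\|\beta\|_2.
\]
Now (\ref{hminus}) follows from (\ref{sobolev}) and (\ref{abound}). The case $\varphi=|F^+|$ follows by cutting off, since $F^+\in W^{1,2}$.
\end{proof}

\subsection{Monotonicity}

Let $g(t)$, $t\in[0,T)$, be the maximal solution of (\ref{rf}) from an ALE metric $g_0$ with bounded curvature on compact time intervals \cite{Shi}. If $T<\infty$, the curvature is unbounded as $t\to T$. Each $g(t)$ is ALE in the same chart, and
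\[
|\nabla^k\Rm|=O(r^{-2-\tau-k})
\]
locally uniformly in $t$. See \cite{DM} and \cite[Theorem 2.2]{YLi}; the maximum principle argument there does not depend on $\Gamma$. This decay justifies the integrations below.

Write the curvature operator in blocks $\left(\begin{smallmatrix}\mathsf A&\mathsf B\\ \mathsf B^t&\mathsf C\end{smallmatrix}\right)$, so that $\mathsf A=F^+$ and $\mathsf B=F^-$. Up to a constant factor, Hamilton's equations \cite{Ha} read
\[
(\p_t-\Delta)\mathsf A=\mathsf A^2+2\mathsf A^\#+\mathsf B\mathsf B^t,\qquad(\p_t-\Delta)\mathsf B=\mathsf A\mathsf B+\mathsf B\mathsf C+2\mathsf B^\#.
\]
They imply the following inequalities, the last two in the weak sense:
\begin{align}
(\p_t-\Delta)|F^+|^2&\le-2|\nabla F^+|^2+C|F^+||F|^2,\label{ev1}\\
(\p_t-\Delta)|F^+|&\le C|F|^2,\label{ev2}\\
(\p_t-\Delta)|F|&\le C_0|\Rm||F|.\label{ev3}
\end{align}

\begin{lemma}\label{lemma:monotone}
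There is a universal $\eps_0>0$ such that (\ref{gap}) implies the following. For every $t\in[0,T)$, the metric $g(t)$ satisfies (\ref{sobolev}), (\ref{halves}) and (\ref{hminus}) with $\theta\le1$, and
\begin{equation}\label{monotone}
\frac d{dt}\|F^+\|_2^2\le-\|\nabla F^+\|_2^2.
\end{equation}
In particular, $\|F(t)\|_2$ is nonincreasing and $\int_0^T\|\nabla F^+\|_2^2\,dt\le1$.
\end{lemma}

\begin{proof}
Integrate (\ref{ev1}), noting that $\p_t\,dV=-R\,dV$ and $|R|\le C|F|$. Whenever $\theta(t)\le\theta_0$, Theorem \ref{thm:hminus} gives
\[
\frac d{dt}\|F^+\|_2^2\le-2\|\nabla F^+\|_2^2+C\int|F^+||F|^2\le-(2-C\theta)\|\nabla F^+\|_2^2.
\]
Choose $\theta_1\le\theta_0$ with $C\theta_1\le1$, and let $\eps_0=\theta_1^2/4$. Then $\theta(0)\le\theta_1/2$. By (\ref{halves}), $\theta(t)$ is nonincreasing as long as it is at most $\theta_1$. By continuity, this remains true on all of $[0,T)$.
\end{proof}

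This fixes the constant $\eps_0$ of Theorem \ref{thm:main}. No further smallness will be required.

\vspace{5mm}

\section{$\eps$-regularity in the presence of bubbles}

The goal of this section is a pointwise bound on $F$ that requires no control of $W^-$. Constants may now depend on $S$.

\begin{thm}\label{thm:epsreg}
Given $S\ge1$, there are $\delta_0>0$ and $C$ as follows. Let $g(t)$, $t\in[-4,0]$, be a complete solution of (\ref{rf}) with bounded curvature on an oriented 4-manifold. Suppose that each $g(t)$ satisfies (\ref{sobolev}), and that $|F|\le\delta\le\delta_0$ everywhere. Then for all $x\in M$,
\begin{equation}\label{epsreg}
|F|(x,0)\le C\int_{-4}^0\|F(t)\|_{L^2(B(x,2))}\,dt+C\delta^2.
\end{equation}
\end{thm}

Some input beyond (\ref{ev3}) is necessary. On a small Eguchi-Hanson bubble, the linear equation for $F^-$ has a stationary solution of unit size and arbitrarily small $L^2$ norm. Lemma \ref{lemma:cs} will rule out such solutions.

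\subsection{Preliminaries}

Throughout this section we assume the hypotheses of Theorem \ref{thm:epsreg}. Balls and distances refer to $g(0)$, and $Q(y,t,r)=B(y,r)\times[t-r^2,t]$. Since $|\Ric|\le C\delta$, the metrics $g(t)$ agree up to a factor $1+C\delta$, and balls of radius $r\le100$ have volume comparable to $r^4$. We use three known estimates.

\begin{enumerate}[label=(\roman*), wide, labelindent=15pt]
\item\label{mv} If $f\ge0$ satisfies $(\p_t-\Delta)f\le\Lambda r^{-2}f$ weakly on $Q(y,t,r)$, with $r\le2$, then
\[
\sup_{Q(y,t,r/2)}f\le C_\Lambda\,r^{-6}\iint_{Q(y,t,r)}f.
\]

\item\label{small} There is $\eta_0>0$ such that if $\int_{B(y,r)}|\Rm|^2\le\eta_0$ at all times in $[t-r^2,t]$, with $r\le 1$, then $|\Rm|\le Cr^{-2}$ on $Q(y,t,r/2)$.

\item\label{l2} We have $\int_{B(x,1)}|\Rm|^2\le C$ at all times.
\end{enumerate}

The first two follow from (\ref{sobolev}) by Moser iteration, the second using $(\p_t-\Delta)|\Rm|\le C|\Rm|^2$. See \cite[Chapter 19]{PLi}, \cite{Ya}, and the proof of \cite[Lemma 3.3]{DW}. The bounded Ricci curvature contributes only lower-order terms. The third is Cheeger and Naber's $L^2$ curvature bound for noncollapsed 4-manifolds with bounded Ricci curvature \cite[Theorem 1.13]{CN}.

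Fix $x$. For $j\ge0$, put $r_j=2^{-j}$ and
\begin{gather*}
U_j=B(x,r_j),\qquad P_j=Q(x,0,r_j),\\
A_j=U_j\setminus U_{j+1},\qquad A_j^*=B(x,2r_j)\setminus B(x,r_j/4).
\end{gather*}
We also write
\[
\sigma=\sup_{P_0}|F^+|,\qquad m_j(t)=\|F(t)\|_{L^2(U_j)},\qquad w_j=\sup_{-1\le t\le0}\|\Rm(t)\|_{L^2(A_j)}.
\]
By (\ref{ev2}), $|F^+|-C\delta^2t$ is a nonnegative subsolution of the heat equation. So \ref{mv} gives
\begin{equation}\label{sigma}
\sigma\le C\iint_{Q(x,0,2)}|F|+C\delta^2.
\end{equation}

\subsection{Estimates on necks}

\begin{lemma}\label{lemma:good}
There is an integer $N_0$, depending only on $S$, as follows. Given $\eta>0$, there is $N$, depending only on $S$ and $\eta$, such that if $\delta_0$ is small enough, then all but at most $N$ indices $j\ge0$ have these two properties.
\begin{enumerate}[label=(\arabic*)]
\item $\int_{A_j^*}|\Rm|^2\le\eta$ for all $t\in[-1,0]$.
\item There is a map $\Phi$ as in Lemma \ref{lemma:cs}, for every $g(t)$, with $r=r_j$, $|\Gamma'|\le N_0$, $\Omega\subset A_j$, and $U_{j+1}\subset D_s\subset U_j$ for all $s$.
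\end{enumerate}
\end{lemma}

\begin{proof}
For $r\le16$, let $V_t(r)=r^{-4}\Vol_{g(t)}B_{g(t)}(x,r)$. By Bishop-Gromov comparison, $V_0$ differs by at most $C\delta$ from a bounded monotone function, and $|V_t-V_0|\le C\delta$. Given $\delta'>0$, if $\delta_0$ is small, then all but at most $C/\delta'$ indices $j$ satisfy
\[
|V_t(r_j/16)-V_t(16r_j)|\le\delta'\qquad\text{for all }t.
\]
For such $j$ we apply the annulus theorem of \cite[\S8]{CN}, whose proof we recall.

Consider a sequence of these balls, rescaled so that $r_j=1$, with $\delta,\delta'\to0$. A subsequence converges to a ball in a metric cone \cite{CC}. The singular set has codimension four \cite[Theorem 1.4]{CN}, so it is at most the vertex. Away from the vertex, the convergence is in $C^{1,\alpha}$ and in $W^{2,q}$ for all finite $q$ \cite{An}. The link is a connected Einstein 3-manifold with $\Ric=2g$, hence is $S^3/\Gamma'$, and the lower volume bound gives $|\Gamma'|\le N_0$.

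Thus, for small $\delta'$ and $\delta_0$, the $g(t)$-annulus of radii $r_j/8$ and $8r_j$ is as close as we wish to a flat one in this topology, with corresponding radial functions. This gives (1) at each time. Taking $\Phi$ from time zero gives (2).
\end{proof}

Fix $\eta\le\eta_0$ small compared with $1/N_0!$, as required in the next proof. Call $j$ \emph{good} if $j\ge2$ and (1) and (2) hold, and \emph{bad} otherwise. There are at most $N+2$ bad indices.

\begin{lemma}\label{lemma:neck}
If $\delta_0$ is small enough, there is $\alpha>0$, depending only on $S$, such that for all $t\in[-1,0]$,
\begin{align}
m_j(t)&\le C\|F(t)\|_{L^2(A_j)}+C\sigma r_j^2&&\text{for good }j,\label{neck1}\\
m_j(t)&\le C2^{-\alpha(j-i)}\big(m_i(t)+\sigma r_i^2\big)&&\text{for all }j\ge i.\label{neck2}
\end{align}
Moreover,
\begin{equation}\label{neck3}
\sum_{j\ge0}w_j\le C.
\end{equation}
\end{lemma}

\begin{proof}
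Fix $t$. For good $j$, apply Lemma \ref{lemma:cs} to $\Lambda^+$, obtaining a domain $D$ with $U_{j+1}\subset D\subset U_j$. We have $|\int_Dp_1(\Lambda^+)|\le C\delta^2<1/(2N_0)$, so the nearest point of $|\Gamma'|^{-1}\Z$ is zero. By (\ref{pont}),
\[
m_{j+1}^2\le\int_D|F|^2=2\int_D|F^+|^2-2\pi^2\int_Dp_1(\Lambda^+)\le C\sigma^2r_j^4+C\int_{A_j}|F|^2.
\]
Since $\int_{A_j}|F|^2=m_j^2-m_{j+1}^2$, this proves (\ref{neck1}). It also gives
\[
m_{j+1}^2\le\vartheta m_j^2+\sigma^2r_j^4
\]
for a constant $\vartheta\in[\frac12,1)$. At the boundedly many bad indices we use $m_{j+1}\le m_j$ instead. Iterating, we obtain (\ref{neck2}).

For (\ref{neck3}), put $f_l=\int_{A_l}|\Rm(t)|^2$, and apply Lemma \ref{lemma:cs} to $\Lambda^-$. For each good $l$ we get a domain $D_l$, with $U_{l+1}\subset D_l\subset U_l$, and a number $\nu_l\in\frac1{N_0!}\Z$ such that
\[
\Big|\int_{D_l}p_1(\Lambda^-)-\nu_l\Big|\le Cf_l.
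\]
If $l$ and $l+1$ are both good, then $D_l\setminus D_{l+1}\subset A_l\cup A_{l+1}$. Hence $|\nu_l-\nu_{l+1}|\le C\eta$, with $C$ universal. We choose $\eta$ so that $C\eta<1/N_0!$, and conclude that $\nu_l=\nu_{l+1}$.

Now fix a good $j$, and let $\rho$ be its distance to the nearest bad index. Note that $1\le\rho\le j$. For $0\le n<\rho$, let $T_n=\sum_{|l-j|\le n}f_l$. By (\ref{pont}), as an inequality of densities,
\[
|\Rm|^2dV\le-C'p_1(\Lambda^-)+C|F|^2dV
\]
for a universal $C'>0$. For $1\le n<\rho$, integrate this over $D_{j-n}\setminus D_{j+n}$. Since $\nu_{j-n}=\nu_{j+n}$, we get
\[
T_{n-1}\le C\big(f_{j-n}+f_{j+n}+r_{j-n}^4\big)\le C(T_n-T_{n-1})+C\,16^{\,n-\rho}.
\]
After increasing $\vartheta<1$, this gives $T_{n-1}\le\vartheta T_n+16^{\,n-\rho}$. We have $T_{\rho-1}\le C$ by \ref{l2}, so iteration yields $f_j=T_0\le C\vartheta^\rho$.

As $t$ was arbitrary, $w_j\le C\vartheta^{\rho/2}$. For bad $j$ we have $w_j\le C$ by \ref{l2}. Each value of $\rho$ occurs for at most $2(N+2)$ indices, so (\ref{neck3}) follows.
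\end{proof}

\subsection{Iteration over scales}

\begin{proof}[Proof of Theorem \ref{thm:epsreg}]
Define
\[
e_j=\sigma+r_j^{-4}\int_{-r_j^2}^0m_j(t)\,dt,\qquad\mu_j=r_j^{-4}\iint_{P_j}|\Rm||F|.
\]
By (\ref{sigma}), $e_0$ is bounded by the right side of (\ref{epsreg}). Also $e_j\to\sigma+(\pi^2/2)^{1/2}|F|(x,0)$ as $j\to\infty$. It therefore suffices to prove that $e_j\le Ce_0$ for all $j$.

We have $\int_{U_i}|\Rm||F|\le\sum_{j\ge i}w_jm_j$ by the Cauchy-Schwarz inequality on each $A_j$. So (\ref{neck2}) and (\ref{neck3}) give
\begin{equation}\label{mubound}
\mu_i\le Cb_ie_i,\qquad\text{where }\ b_i=\sum_{j\ge i}2^{-\alpha(j-i)}w_j,\qquad\sum_ib_i\le C.
\end{equation}

Let $q_i$ be the bounded solution on $M\times[-1,0]$ of
\[
(\p_t-\Delta)q_i=C_0|\Rm||F|\,\mathbf 1_{P_i},\qquad q_i(-1)=0,
\]
with $C_0$ from (\ref{ev3}). Then $q_i\ge q_{i+1}\ge0$. Since $|R|\le C\delta$, we have $\int_Mq_i(t)\,dV\le Cr_i^4\mu_i$ for all $t$. The function $(|F|-q_0)_+$ is a subsolution of the heat equation on $P_0$, and $q_i-q_{i+1}$ is a solution on $P_{i+1}$. By \ref{mv},
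\[
\sup_{P_1}\,(|F|-q_0)_+\le Ce_0,\qquad\sup_{P_{i+2}}\,(q_i-q_{i+1})\le C\mu_i.
\]
Hence on $P_k$, for $k\ge1$, we have $|F|\le Ce_0+C\sum_{i\le k-2}\mu_i+q_{k-1}$. Integrating,
\begin{equation}\label{average}
r_k^{-6}\iint_{P_k}|F|\le Ce_0+C\sum_{i<k}\mu_i.
\end{equation}

Suppose that $j$ is good, and let $(y,t)\in A_j\times[-r_j^2,0]$. The cylinder $Q(y,t,r_j/4)$ lies in both $A_j^*\times[-1,0]$ and $P_{j-1}$. By \ref{small}, $|\Rm|\le Cr_j^{-2}$ on $Q(y,t,r_j/8)$. Then (\ref{ev3}) and \ref{mv} give
\[
|F|(y,t)\le Cr_j^{-6}\iint_{P_{j-1}}|F|.
\]
Combining this with (\ref{neck1}), (\ref{mubound}) and (\ref{average}), we obtain
\[
e_j\le Ce_0+C\sum_{i<j}b_ie_i.
\]
If instead $j\ge1$ is bad, we use the trivial bound $e_j\le16e_{j-1}$.

Let $b_i'=b_i+1$ if $i+1$ is bad, and $b_i'=b_i$ otherwise. Then $\sum b_i'\le C$, and for all $j\ge1$ we have $e_j\le Ce_0+C\sum_{i<j}b_i'e_i$. The discrete Gronwall inequality gives
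\[
e_j\le Ce_0\exp\Big(C\sum_ib_i'\Big)\le Ce_0.\qedhere
\]
\end{proof}

\vspace{5mm}

\section{Curvature decay in $L^2\cap L^\infty$}

We now prove long-time existence and Theorem \ref{thm:main}$a$. From here on, $g(t)$ is the maximal solution from a metric satisfying (\ref{gap}), and constants may depend on $|\Gamma|$.

We first rescale Theorem \ref{thm:epsreg}. There are $\delta_1\in(0,\frac18]$ and $C_1$ with the following property. Let $K=\|F(t_0)\|_\infty>0$ be attained at $x$, and suppose that
\begin{equation}\label{hyp}
4r^2\le t_0,\qquad Kr^2\le\delta_1,\qquad|F|\le2K\ \text{ on }M\times[t_0-4r^2,t_0].
\end{equation}
Then, with the ball taken in $g(t_0)$,
\begin{equation}\label{rescaled}
Kr^2\le C_1r^{-2}\int_{t_0-4r^2}^{t_0}\|F(t)\|_{L^2(B(x,2r))}\,dt.
\end{equation}
Indeed, we apply (\ref{epsreg}) with $\delta=2Kr^2$, and absorb the term $C\delta^2$ by taking $\delta_1$ small.

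As in \cite[Theorem 4.1]{DW}, we bound $t\|F(t)\|_\infty$ by considering the first times at which it reaches successive levels. Here we show directly that each level costs a definite amount of energy.

\begin{thm}\label{thm:sup}
There is $K_0\ge1$, depending only on $|\Gamma|$, such that $t\|F(t)\|_\infty\le K_0$ for all $t\in[0,T)$.
\end{thm}

\begin{proof}
The function $t\|F(t)\|_\infty$ is continuous and vanishes at $t=0$. For each $n\ge1$ such that it attains the value $2^n$, let $t_n$ be the first time at which it does so. Put
\[
\ell_n=\delta_12^{-n}t_n,\qquad I_n=[t_n-4\ell_n,t_n]\subset[t_n/2,t_n].
\]
Then (\ref{hyp}) holds with $t_0=t_n$, $K=2^n/t_n$ and $r^2=\ell_n$, and $Kr^2=\delta_1$.

Write $\mathcal D(t)=\|\nabla F^+(t)\|_2^2$. Let $\varphi$ be a cutoff for $B(x,2r)$ supported in $B(x,4r)$. Volume comparison gives $\|\nabla\varphi\|_2\le Cr$ throughout $I_n$. By (\ref{hminus}), $\|F\|_{L^2(B(x,2r))}^2\le C(\ell_n\mathcal D)^{1/2}$. So (\ref{rescaled}) becomes
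\[
\delta_1\le C\ell_n^{-1}\int_{I_n}(\ell_n\mathcal D)^{1/4}\,dt.
\]
Recall that $\int_0^T\mathcal D\le1$. For any measurable $J\subset I_n$, H\"older's inequality on $J$ and on its complement gives
\begin{equation}\label{split}
\delta_1\le C\Big(\int_J\mathcal D\Big)^{1/4}+C\Big(\frac{|I_n\setminus J|}{\ell_n}\Big)^{3/4}.
\end{equation}

If $n'>n$ and $I_{n'}$ meets $I_n$, then $t_{n'}\le2t_n$, so $\ell_{n'}\le2^{1+n-n'}\ell_n$. For an integer $k\ge1$, the set
\[
J_n=I_n\setminus\bigcup_{n'\ge n+k}I_{n'}
\]
therefore satisfies $|I_n\setminus J_n|\le16\cdot2^{-k}\ell_n$. Fix $k$, depending only on $|\Gamma|$, so that the last term of (\ref{split}) is at most $\delta_1/2$ for $J=J_n$. Then $\int_{J_n}\mathcal D\ge c$, where $c>0$ depends only on $|\Gamma|$. The sets $J_k,J_{2k},\dots$ are disjoint, so at most $1/c$ of them exist. This bounds $n$.
\end{proof}

The next lemma is \v Se\v sum's argument \cite{Se}, which applies equally at infinite time.

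\begin{lemma}\label{lemma:sesum}
If $\|\Ric(t)\|_\infty$ is bounded and integrable on $[0,T)$, where $T\le\infty$, then $|\Rm|$ is bounded on $M\times[0,T)$.
\end{lemma}

\begin{proof}
Otherwise there are $t_i\to T$ and $x_i\in M$ with
\[
\lambda_i=|\Rm|(x_i,t_i)=\sup_{M\times[0,t_i]}|\Rm|\to\infty.
\]
By Shi's estimates \cite{Shi} and the volume bound from (\ref{sobolev}), a subsequence of $(M,\lambda_ig(t_i),x_i)$ converges smoothly to a complete manifold. The limit is Ricci-flat and not flat.

Given $\epsilon>0$, choose $t_*<T$ with $\int_{t_*}^T\|\Ric\|_\infty\,dt\le\epsilon$. For large $i$ we have $e^{-2\epsilon}g(t_*)\le g(t_i)\le e^{2\epsilon}g(t_*)$. Since $g(t_*)$ has bounded geometry, its small balls have almost Euclidean volume, uniformly in the center. Hence every ball in the limit has at least $e^{-8\epsilon}$ times the Euclidean volume. As $\epsilon$ is arbitrary, the limit is flat by the equality case of Bishop's theorem. This is a contradiction.
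\end{proof}

\begin{proof}[Proof of long-time existence and Theorem \ref{thm:main}$a$]
If $T$ were finite, Theorem \ref{thm:sup} and Lemma \ref{lemma:sesum} would bound the curvature on $[0,T)$. So $T=\infty$. The monotonicity statement is in Lemma \ref{lemma:monotone}.

Given $t_1>0$ with $F(t_1)\not\equiv0$, choose $t_0\in(t_1/2,t_1]$ to maximize $(t-t_1/2)\|F(t)\|_\infty$. Put $s=t_0-t_1/2$ and $K=\|F(t_0)\|_\infty$. Then $|F|\le2K$ on $M\times[t_0-s/2,t_0]$, and $Ks\le K_0$ by Theorem \ref{thm:sup}. So (\ref{hyp}) holds with $r^2=\delta_1s/K_0$, and (\ref{rescaled}) gives $Kr^2\le4C_1\|F(t_1/2)\|_2$. Therefore
\[
\frac{t_1}2\|F(t_1)\|_\infty\le Ks\le C\|F(t_1/2)\|_2.\qedhere
\]
\end{proof}

\vspace{5mm}

\section{Improved decay for $F^+\in L^p$}

The rate $1/t$ just fails to be integrable. We improve it using the $L^p$ norm of $F^+$, in the spirit of \cite[\S5]{DW}. Fix $p$ as in Theorem \ref{thm:main}$b$, and put
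\[
y(t)=\int_M|F^+|^p,\qquad z(t)=\int_M|F^+|^2,\qquad\gamma=\frac{4-p}{2(2-p)}>1.
\]
Since $p>4/(2+\tau)$, the function $y$ is finite and locally bounded. Constants in this section may depend on $|\Gamma|$, $p$ and $y(0)$.

\begin{lemma}\label{lemma:ode}
In the integrated sense, we have
\begin{equation}\label{odey}
y'\le C\|F^+\|_\infty^{p-1}z\le C\|F\|_\infty\,y
\end{equation}
and
\begin{equation}\label{odez}
z'\le-S^{-1}y^{-\frac1{2-p}}z^\gamma.
\end{equation}
\end{lemma}

\begin{proof}
Since $p>1$, (\ref{ev2}) gives $(\p_t-\Delta)|F^+|^p\le C|F^+|^{p-1}|F|^2$ weakly. Integrate against cutoffs $\zeta\to1$ with $\|\Delta\zeta\|_\infty\to0$, and use (\ref{halves}). This gives the first inequality in (\ref{odey}). The second follows from $z\le\|F^+\|_\infty^{2-p}y$.

By (\ref{monotone}) and (\ref{sobolev}), $z'\le-S^{-1}\|F^+\|_4^2$. H\"older's inequality gives
\[
z\le y^{\frac2{4-p}}\Big(\int|F^+|^4\Big)^{\frac{2-p}{4-p}},
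\]
and (\ref{odez}) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}$b$]
We may assume that $z>0$, since $z$ stays zero once it vanishes. By (\ref{odez}),
\begin{equation}\label{intz}
z(t)^{1-\gamma}\ge c\int_1^ty(s)^{-\frac1{2-p}}\,ds
\end{equation}
for a constant $c>0$. We use this three times.

First, Theorem \ref{thm:sup} and (\ref{odey}) give $y'\le Ct^{1-p}$, so $y\le Ct^{2-p}$ for $t\ge1$. Then (\ref{intz}) gives $z^{1-\gamma}\ge c\log t$. By part (a), $t\|F(t)\|_\infty\to0$, at a rate depending only on the allowed quantities.

Second, it follows from (\ref{odey}) that $y'\le\frac{2-p}{2t}\,y$ after a controlled time. Hence $y\le Ct^{(2-p)/2}$ for $t\ge1$, and (\ref{intz}) gives $z^{1-\gamma}\ge c(t^{1/2}-1)$. By part (a), $\|F(t)\|_\infty\le Ct^{-1-\beta}$ for $t\ge1$, where $\beta=\frac1{4(\gamma-1)}>0$.

Third, $\|F(t)\|_\infty$ is now integrable on $[1,\infty)$, so $y\le C$ by (\ref{odey}). Then (\ref{intz}) gives $z^{1-\gamma}\ge c(t-1)$. Since $z\le1$ and $\frac1{\gamma-1}=\frac{2(2-p)}p$, we obtain
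\[
\|F(t)\|_2=\sqrt{2z}\le Ct^{1-\frac2p}.
\]
Part (a) now gives $\|F(t)\|_\infty\le Ct^{-2/p}$.
\end{proof}

\vspace{5mm}

\section{Convergence of $g(t)$}

\begin{proof}[Proof of Theorem \ref{thm:main}$c$]
By part (b),
\[
\int_t^\infty\|\Ric\|_\infty\,ds\le Ct^{1-\frac2p}\qquad\text{for }t\ge1.
\]
So the metrics $g(t)$ are uniformly equivalent, and converge uniformly to a continuous metric $g_\infty$ at the stated rate. Interpolating between the two bounds in (b) gives $\|\Ric(t)\|_q\le Ct^{\frac2q-\frac2p}$ for $q\ge2$. This is integrable when $q>\frac{2p}{2-p}$, which proves convergence in $L^q$.

By Lemma \ref{lemma:sesum}, the curvature is bounded on $M\times[0,\infty)$. Shi's estimates and the volume bound then give uniformly bounded geometry for $t\ge1$. By interpolation, for all $k$ and all $\epsilon\in(0,1)$,
\[
\|\nabla^k\Ric(t)\|_\infty\le C_{k,\epsilon}\|\Ric(t)\|_\infty^{1-\epsilon},
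\]
where the constant may depend on $g_0$. The right side is integrable for small $\epsilon$. Hence $g(t)\to g_\infty$ uniformly with all derivatives, and $F_{g_\infty}\equiv0$.

For each $t$, the difference $g(t)-g_0$ tends to zero at spatial infinity. By uniform convergence, so does $g_\infty-g_0$. Thus $g_\infty$ is complete and Ricci-flat, with Euclidean volume growth and the same cone at infinity as $g_0$. Its curvature is in $L^2$, by \cite[Theorem 1.13]{CN} applied to large balls. It is therefore ALE, by Bando, Kasue and Nakajima \cite{BKN}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Part (a) follows from Theorem \ref{thm:main}$c$ and the classification in \cite{Kr,Wr}. In part (b), we have $\kappa(g_0)=0$, because $\kappa$ depends only on $M$ and its oriented cone. Hence $\|F\|_2^2=\frac12\|E\|_2^2=2\|F^+\|_2^2$, and either hypothesis gives (\ref{gap}).
\end{proof}

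\vspace{5mm}

\section{Optimality of the threshold}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Put $n=m^2+m+1$. Let $X$ be the quotient of $\mathbb C\times(\mathbb C^2\setminus\{0\})$ by $\mathbb C^*$ acting with weights $(-n,1,m^2)$. By Apostolov and Rollin \cite[Theorem 1]{AR}, the orbifold $X$ has a scalar-flat K\"ahler ALE metric, with a cyclic group of order $n$ at infinity. For this metric $F^+=0$, and $p_1(\Lambda^+)$ is the square of the first Chern form.

Let $H$ be the class of the line bundle of weight one. The compact curve $\Sigma=\{z_0=0\}$ has class $-nH$, and $H\cdot\Sigma=1/m^2$. Also $c_1(X)=(1+m^2-n)H=-mH$. Therefore
\[
\kappa=c_1(X)^2=\frac mn\,c_1(X)\cdot\Sigma=-\frac1n,\qquad\|F\|_2^2=\frac{2\pi^2}n.
\]

If $m=1$, then $X$ is smooth and we take $M=X$. If $m\ge2$, then $X$ has one singular point, of type $\frac1{m^2}(1,m(m-1)-1)$. This is the cone at infinity of a Ricci-flat K\"ahler ALE manifold $X'$, a free $\Z_m$-quotient of a Gibbons-Hawking space \cite{Su,Wr}. On $X'$ we have $F\equiv0$. Scale lengths on $X'$ by $\lambda$, and glue it into $X$ along an annulus of radius comparable to $\lambda^{1/2}$. Call the resulting manifold $M$.

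On the annulus, the two metrics differ from the flat one by $O(r^2)$ and $O(\lambda^4r^{-4})$, with corresponding bounds on derivatives. So the glued metric has bounded curvature there, while the volume of the annulus tends to zero. As $\lambda\to0$, we get $\|F\|_2^2\to2\pi^2/n$ and $\kappa\to-1/n$. Since $\kappa$ depends only on $M$ and its cone, it equals $-1/n$. Every ALE metric on $M$ with this cone thus satisfies $\|F\|_2^2\ge2\pi^2|\kappa|=2\pi^2/n$.
\end{proof}

\begin{rmk}
Without the topological assumption of Corollary \ref{cor:main}$b$, neither half of (\ref{gap}) suffices. The Burns metric on the blow-up of $\mathbb C^2$ has $F^+\equiv0$, but its charge is $-1$. For the other half, take a Gibbons-Hawking orbifold with one double and one simple center, and glue a small Eguchi-Hanson space with \emph{reversed} orientation into the singular point. As above, $\|\Ric\|_2$ can be made arbitrarily small. But the intersection form is indefinite, so this manifold carries no ALE gravitational instanton.
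\end{rmk}

\end{document}
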